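\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\hat{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\hat{\mathcal{A}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Integrable germs of diffeomorphisms]{Integrable germs of diffeomorphisms: convergence of normal forms, first integrals and conjugacies}
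\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A commuting family of germs of biholomorphisms of $(\CC^n,0)$ is called integrable if it preserves $p$ commuting vector fields and $n-p$ of their common first integrals. We prove that every such family has a convergent Poincar\'e--Dulac normalization, and that each of its members is the time-one map of a holomorphic flow composed with a germ of finite order. Nothing is assumed about resonances, small divisors or non-degeneracy, and the first integrals may be merely formal. In particular, Liouville integrable symplectic maps have a convergent Birkhoff normalization at every fixed point.

We also prove that a singular foliation of codimension $q$ with $q$ independent formal first integrals has $q$ independent holomorphic ones if $q\leqslant2$, or if the formal ones form a regular sequence; and that formally conjugate integrable systems are analytically conjugate if regular points are dense in the singular fiber. An example in dimension seven shows that these two statements fail without some such hypothesis.
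\end{abstract}

\maketitle

\section{Introduction}

Near a fixed point, an analytic dynamical system can be simplified by formal changes of coordinates. The series which arise in this way (normalizing transformations, infinitesimal generators, first integrals, conjugacies) diverge in general. One expects them to converge when the system is {\it integrable}. The purpose of this article is to determine to what extent this is true.

For vector fields, the question of normalization has a complete answer. J.~Vey \cite{Vey} proved convergence for non-degenerate Liouville integrable Hamiltonians, and H.~Ito \cite{Ito89} for non-resonant ones. N.T.~Zung removed both restrictions \cite{Zung05}, and did the same \cite{Zung02} for systems which are integrable in the sense of Bogoyavlenskij \cite{Bog}. First integrals of Darboux type are allowed in \cite{JRZ}. L.~Stolovitch \cite{Sto} obtained convergence from formal complete integrability together with a small divisors condition.

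Much less is known for diffeomorphisms. Ito treated integrable symplectic maps at non-resonant fixed points and at certain simple resonances \cite{Ito89,Ito97}. X.~Zhang \cite{Zhang} treated germs with $n-1$ first integrals and an eigenvalue off the unit circle. Our starting point is the work of K.~Jiang and L.~Stolovitch \cite{JS} on $p$ commuting germs with $n-p$ first integrals. They find a formal normal form for non-degenerate families, under a hypothesis on the resonances, and show that it is reached analytically when the family is moreover of Poincar\'e type. To our knowledge, no counterpart of Zung's theorem for maps has been available, even in the symplectic case.

We write $\cO=\CC\{z\}$ and $\hO=\CC[[z]]$, where $z=(z_1,\ldots,z_n)$. A {\it formal meromorphic function} is an element of the fraction field of $\hO$. Vector fields are {\it independent} if their wedge product is not identically zero, and functions are independent if their differentials are. All diffeomorphisms fix the origin.

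\begin{definition}[Integrability]\label{def:int}
An \textbf{integrable system} of type $(p,q)$, with $p+q=n$, consists of
\begin{itemize}
\item $p$ independent, pairwise commuting germs of meromorphic vector fields $X_1,\ldots,X_p$ on $(\CC^n,0)$;
\item $q$ independent formal meromorphic functions $F_1,\ldots,F_q$ with $X_iF_j=0$.
\end{itemize}
The system is \textbf{holomorphic} if the $X_i$ and $F_j$ are. A \textbf{symmetry} of the system is a formal diffeomorphism which preserves every $X_i$ and every $F_j$. A family of commuting germs of biholomorphisms is \textbf{integrable} if its members are symmetries of one and the same integrable system.
\end{definition}

This is the discrete form of Bogoyavlenskij's notion (compare \cite{Yag}), except that we allow poles and divergent first integrals. It includes the Liouville integrable symplectic maps of \cite{Ves}, for which $X_i$ is the Hamiltonian vector field of $F_i$. We prove three results.

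{\it Normal forms.} Every integrable family has a convergent Poincar\'e--Dulac normalization, and each of its members embeds in a holomorphic flow up to a factor of finite order (Theorem~\ref{thm:main}). There is no further hypothesis. As in \cite{Zung02,Zung05}, the generators are recovered as periods along paths which follow approximate orbits. We compute these periods as power series in a single chart of the blow-up of the origin. This is why formal first integrals are enough, which strengthens Zung's theorem for vector fields as well.

{\it First integrals.} Let a germ of holomorphic foliation of codimension $q$ have $q$ independent first integrals $F_j\in\hO$. It has $q$ independent holomorphic first integrals if $q=1$, by a theorem of Mattei and Moussu \cite{MM}, or if $dF_1\wedge\cdots\wedge dF_q$ vanishes only in codimension at least two, by a theorem of Malgrange \cite{Mal}. We reach the same conclusion whenever $q=2$, and for any $q$ when the $F_j$ form a regular sequence (Theorem~\ref{thm:fi}). A question of D.~Cerveau asks whether formal first integrals of a vector field on $(\CC^3,0)$ force holomorphic ones. A single formal first integral does not \cite{BKRR}; our theorem shows that two independent ones always do.

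{\it Conjugacies.} Two formally conjugate holomorphic integrable systems are analytically conjugate, provided that regular points are dense in the fiber through the origin (Theorem~\ref{thm:conj}). The analytic conjugacy respects the symmetries and, in the Hamiltonian case, the symplectic form. The closest earlier results that we know concern non-degenerate singularities \cite{Vey}, one degree of freedom \cite{CdV}, or Lagrangian singularities satisfying a finiteness condition \cite{Gar}.

The last two results rest on Gabrielov's rank theorem, applied to the relation ``being on the same leaf''. Unlike the first one, they cannot hold unconditionally (Example~\ref{ex:counter}).

The next example explains why the vector fields of Definition~\ref{def:int} cannot be replaced by commuting diffeomorphisms, or be allowed to diverge.

\begin{example}
Let $\Phi(z)=e^{2\pi\sqrt{-1}\alpha}z+z^2$, where $\alpha$ is an irrational number for which $\Phi$ is not linearizable. Then $\Phi$ preserves a nonzero formal vector field. It is also a non-degenerate, weakly non-resonant system of type $(1,0)$ in the sense of \cite{JS}. Yet its normalization diverges. The exact relation between the two notions of integrability is given in Corollary~\ref{cor:JS}.
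\end{example}

\section{Preliminaries and statement of the theorem}

We freely use the following classical facts. The ring $\hO$ is faithfully flat over $\cO$; in particular, a formal power series which is a quotient of two convergent ones converges. A prime ideal of $\cO$ generates a prime ideal of $\hO$; in particular, a formal power series $h(w)$ with $h(0)=0$ converges if $B(w,h(w))=0$ for some convergent $B\neq0$. A formal vector field $Y$ vanishing at $0$ has a formal flow $\exp(sY)$, whose Taylor coefficients are entire functions of $s$.

Commuting diffeomorphisms $\Phi_1,\ldots,\Phi_m$ are in {\it Poincar\'e--Dulac normal form} if each of them commutes with the semi-simple parts of all the matrices $D\Phi_j(0)$. The first lemma is the Jordan decomposition in the groups of jets.

\begin{lemma}[\cite{Cha}; see also {\cite[Lemma 2.1]{JS}}]\label{lem:jordan}
Commuting formal diffeomorphisms $\Phi_1,\ldots,\Phi_m$ can be written in a unique way as $\Phi_i=S_i\circ\exp N_i$, where the $S_i$ are formal diffeomorphisms which are linear and diagonal in a common system of formal coordinates, the $N_i$ are formal vector fields vanishing at $0$ with nilpotent linear parts, and all the $S_i$ and $N_j$ commute.
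\end{lemma}

In these coordinates, let $A$ be the Zariski closure of the group of diagonal matrices generated by the $S_i$. We regard $A$ as a group of formal diffeomorphisms. As such it does not depend on the choice of coordinates.

\begin{lemma}\label{lem:inv}
A formal meromorphic function, vector field or differential form which is invariant under the $\Phi_i$ is invariant under $A$ and under the flows of the $N_i$.
\end{lemma}

\begin{proof}
Once denominators are cleared, invariance under a formal diffeomorphism $g$ is expressed by polynomial equations in the Taylor coefficients of $g$. For $g=a\circ\exp(\sum t_iN_i)$ with $a\in A$, each equation reads $\sum_\chi\chi(a)P_\chi(t)=0$, a finite sum over distinct characters of $A$ with polynomial coefficients $P_\chi$. It holds when $t=k\in\ZZ^m$ and $a=S^k:=S_1^{k_1}\cdots S_m^{k_m}$. The characters $k\mapsto\chi(S^k)$ of $\ZZ^m$ are distinct, hence linearly independent over the polynomials. So every $P_\chi$ vanishes.
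\end{proof}

In particular $A$ commutes with the $N_i$. Here is our main theorem.

\begin{theorem}\label{thm:main}
Let $\Phi_1,\ldots,\Phi_m$ be an integrable family of commuting germs of biholomorphisms of $(\CC^n,0)$. Then the vector fields $N_i$ and all the elements of $A$ converge. Moreover:
\begin{enumerate}
\item a germ of biholomorphism tangent to the identity conjugates the family to a Poincar\'e--Dulac normal form;
\item $\Phi_i=R_i\circ\exp Y_i$, where $R_i$ is a holomorphic symmetry of finite order, $Y_i$ is a holomorphic vector field whose flow consists of symmetries, and all the $R_i$ and $Y_j$ commute;
\item if the $\Phi_i$ preserve a constant symplectic form, then the conjugacy and the $R_i$ can be chosen symplectic, and the $Y_i$ Hamiltonian.
\end{enumerate}
\end{theorem}

If the $X_i$ are holomorphic and vanish at $0$, the theorem applies to the maps $\exp(tX_i)$. For generic $t$ these have the same resonances as the $X_i$, so the $X_i$ have a convergent simultaneous normalization. We state the symplectic case separately.

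\begin{corollary}
Let $\Phi$ be a germ of holomorphic symplectic map of $(\CC^{2d},0)$ with $d$ independent meromorphic first integrals in involution. Whatever its linear part, $\Phi$ has a convergent Birkhoff normalization, and some iterate of $\Phi$ is the time-one map of a holomorphic Hamiltonian flow.
\end{corollary}

\begin{corollary}\label{cor:JS}
Let $(\Phi_1,\ldots,\Phi_p,F_1,\ldots,F_q)$ satisfy the hypotheses of \cite[Theorem 2.6]{JS}, with convergent $\Phi_i$. The normal form of that theorem is reached by a convergent transformation if and only if the family is integrable in the sense of Definition~\ref{def:int}.
\end{corollary}

\begin{proof}
It is shown in \cite[Section 3]{JS} that every Poincar\'e--Dulac normal form of such a family has the stated shape, so one implication follows from Theorem~\ref{thm:main}. Conversely, in that normal form the $k$-th component of $\Phi_i$ is $z_k$ times a series in the invariant monomials of the linear parts. The exponents of these monomials span a space of dimension $q$ \cite[Lemma 3.1]{JS}, and the $F_j$ are series in the same monomials \cite[Lemma 2.2]{JS}. The diagonal linear vector fields which annihilate them form a space of dimension $p$. Any basis of it can serve as $X_1,\ldots,X_p$.
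\end{proof}

\section{Proof of the theorem}

We fix an integrable system $(X_1,\ldots,X_p,F_1,\ldots,F_q)$.

\begin{proposition}\label{prop:key}
Let $Y$ be a formal vector field vanishing at $0$ such that $[Y,X_i]=0$ and $YF_j=0$ for all $i,j$. If $\Theta=\exp Y$ converges, then $Y$ converges.
\end{proposition}

\begin{proof}
Over the formal meromorphic functions, the $X_i$ span the kernel of $dF$. Hence $Y=\sum c_iX_i$, and $[X_j,Y]=0$ gives $X_jc_i=0$. We may assume $p\geqslant1$. We shall express $c_i$ as the time spent by the flow of $X_i$ along a convergent path from $z$ to $\Theta(z)$.

\smallskip\noindent{\it Step 1: a chart.}
Among the $p\times p$ minors of the matrix $(X_iz_j)$, choose one of lowest order at $0$; the order of a quotient is the difference of the orders. Write $z=(x,y)\in\CC^p\times\CC^q$ so that this minor is $\det(X_ix_j)$. Then $\det(\partial_yF)\neq0$. Let $b\in\cO$ be a least common denominator of the components of the $X_i$. Choose $z_0\in\CC^n$ outside the zero sets of the initial forms of $b$, of the denominators of the $F_j$, and of the numerators and denominators of the two determinants. Put
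\[
\kappa(t,w)=t(z_0+w),\qquad \cA=\CC\{t,w\},\qquad\hA=\CC[[t,w]],
\]
where $t\in\CC$ and $w\in\CC^n$. We compose all functions with $\kappa$, and let vector fields act in the variable $w$, with $t$ as a parameter. Then the components of the $X_i$ lie in $\cA[1/t]$, the $F_j$ and $c_i$ lie in $\hA[1/t]$, and both determinants are units times powers of $t$.

There are combinations $V_j=\sum_ib_{ji}X_i$, with $b_{ji}\in\cA[1/t]$, of the form $V_j=\partial_{x_j}+\sum_la_{jl}\partial_{y_l}$. By Cramer's rule and the choice of the minor, $a_{jl}\in\cA$. The bracket $[V_j,V_l]$ is a combination of the $X_i$ without $x$-components, so it is zero. This gives $V_jb_{li}=V_lb_{ji}$. The fields $tV_j$ are holomorphic in $(t,w)$, commute, and are linearly independent at the origin. Straightening them, we can solve the equations $V_j\theta_i=b_{ji}$. We obtain functions
\begin{equation}\label{eq:time}
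\theta_1,\ldots,\theta_p\in\cA[1/t]\quad\text{with}\quad X_j\theta_i=\delta_{ij}.
\end{equation}
Note that any element of $\hA[1/t]$ can be evaluated at a point $\beta\in\hA^n$ with $\beta\equiv\kappa\pmod{t^2}$, by substituting $\beta/t-z_0$ for $w$.

\smallskip\noindent{\it Step 2: a convergent path.}
Let $k$ be a large integer; the letter $C$ denotes constants independent of $k$. For $s\in[0,1]$ put
\[
\Theta_s=j^k\exp(sY)+s(\Theta-j^k\Theta),\qquad E_s=\exp(-sY)\circ\Theta_s,
\]
where $j^k$ is the Taylor polynomial of degree $k$. The $\Theta_s$ form an analytic family of germs of biholomorphisms. The formal diffeomorphisms $E_s$ have the same $k$-jet as the identity, and $E_0=E_1=\id$. Consider the convergent vector fields
\[
X_i^s=\Theta_s^*X_i=E_s^*X_i,\qquad
\xi_s=(D\Theta_s)^{-1}\partial_s\Theta_s=E_s^*Y+(DE_s)^{-1}\partial_sE_s .
\]
A symmetry multiplies $b$ by a unit, so the initial form of $b\circ\Theta_s$ is a nonzero multiple of that of $b$. Therefore the components of $t^CX_i^s$ are holomorphic near $\{t=w=0\}\times[0,1]$. Modulo $t^{k-C}$ we have $X_i^s\equiv X_i$ and $\xi_s\equiv Y=\sum c_iX_i$. By Cramer's rule we can thus write
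\[
\xi_s=\sum_i\tau_i^sX_i^s+\eta_s,
\]
where $\eta_s$ has no $x$-components, and where $t^C\tau_i^s$ and $t^{C-k}\eta_s$ are holomorphic near $\{t=w=0\}\times[0,1]$.

Consider the differential equation $\partial_s\beta_s=-\eta_s(\beta_s)$ with $\beta_0=\kappa$. Written for the unknown $\beta_s/t-z_0$, it has a holomorphic right-hand side which vanishes at $t=0$. Its solution therefore exists for $s\in[0,1]$ and is holomorphic in $(t,w)$ on a fixed neighborhood of the origin. Moreover $\beta_s-\kappa$ has no $x$-components and is divisible by $t^{k-C}$.

\smallskip\noindent{\it Step 3: the path closes up.}
The formal path $\gamma_s=E_s\circ\beta_s$ satisfies
\begin{equation}\label{eq:path}
\partial_s\gamma_s=\bigl(DE_s\,(\xi_s-E_s^*Y-\eta_s)\bigr)(\beta_s)
=\sum_i\bigl(\tau_i^s(\beta_s)-c_i(\gamma_s)\bigr)X_i(\gamma_s).
\end{equation}
Hence $F_j(\gamma_s)$ and $c_i(\gamma_s)$ do not depend on $s$. Since $\gamma_0=\kappa$ and $\gamma_1=\beta_1$, we get $F(\beta_1)=F(\kappa)$. Write $\beta_1=\kappa+(0,\delta)$. Taylor's formula gives $\bigl(\partial_yF(\kappa)+O(t^{k-C})\bigr)\delta=0$. For large $k$ this matrix is invertible over $\hA[1/t]$. So $\delta=0$ and $\gamma_1=\gamma_0$. By \eqref{eq:time} and \eqref{eq:path},
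\[
0=\theta_i(\gamma_1)-\theta_i(\gamma_0)=\int_0^1\tau_i^s(\beta_s)\,ds-c_i\circ\kappa .
\]
Thus $c_i\circ\kappa\in\cA[1/t]$, and $Y\circ\kappa=\sum_dt^dY^{(d)}(z_0+w)$ converges, where $Y^{(d)}$ is the homogeneous part of degree $d$ of $Y$. The polynomials $Y^{(d)}$ therefore grow at most geometrically with $d$ on a small ball around $z_0$. By Cauchy's estimates at $z_0$, the same holds on the unit ball. So $Y$ converges.
\end{proof}

\noindent\textbf{End of the proof of Theorem \ref{thm:main}}

By Lemma~\ref{lem:inv}, the group $A$ and the flows of the $N_i$ consist of symmetries. The identity component $A^0$ of $A$ is an algebraic torus, so its Lie algebra has a basis of formal vector fields $Y$ with $\exp Y=\id$. These converge by Proposition~\ref{prop:key}, and hence so do all elements of $A^0$.

Let $e$ be the index of $A^0$ in $A$. Then $S_i^e=\exp(eY_i')$ for some $Y_i'$ in the Lie algebra of $A^0$. The germ $\exp(eN_i)=S_i^{-e}\circ\Phi_i^e$ converges, so $N_i$ converges by Proposition~\ref{prop:key}. It follows that $S_i$ converges. As $A$ is generated by $A^0$ and the $S_i$, all its elements converge. Assertion (2) holds with $R_i=S_i\circ\exp(-Y_i')$ and $Y_i=Y_i'+N_i$.

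The maximal compact subgroup $A_c$ of $A$ is a finite union of cosets of a compact torus generated by periodic holomorphic vector fields. Its elements are thus defined on a common neighborhood of $0$, and Bochner's average
\begin{equation}\label{eq:bochner}
\Psi=\int_{A_c}Dg(0)^{-1}\circ g\;dg
\end{equation}
is holomorphic and tangent to the identity. It satisfies $\Psi\circ g=Dg(0)\circ\Psi$ for $g\in A_c$, and then for all $g\in A$, because $A_c$ is Zariski dense. So $\Psi\circ\Phi_i\circ\Psi^{-1}$ commutes with $DS_j(0)$, which is the semi-simple part of $D\Phi_j(0)$. This proves (1).

If the $\Phi_i$ preserve a constant symplectic form $\omega$, so do $A$ and the $N_i$, by Lemma~\ref{lem:inv}. Hence the $R_i$ are symplectic and the $Y_i$ are Hamiltonian. The forms $\Psi_*\omega$ and $\omega$ agree at $0$ and are invariant under the linear parts of the elements of $A$. Moser's path method, applied with the radial primitive of $\Psi_*\omega-\omega$, gives a germ tangent to the identity which commutes with these linear maps and carries $\Psi_*\omega$ to $\omega$. Composing it with $\Psi$ proves (3). \qed

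\section{From the formal to the analytic category}

We shall use two theorems of local analytic geometry. The dimension of an ideal means the Krull dimension of the quotient ring.

\begin{theorem}[Gabrielov \cite{Gab73}; see also \cite{BCR}]\label{thm:gab}
Let $\phi:(T,0)\to(\CC^N,0)$ be a holomorphic map germ of generic rank $r$, with $T$ reduced and irreducible. Let $\hat P$ be the ideal of formal power series $f$ with $f\circ\phi=0$. Then $\dim\hat P\geqslant r$. If equality holds, then $\hat P$ is generated by convergent series, and every formal series $f$ such that $f\circ\phi$ converges is congruent modulo $\hat P$ to a convergent series.
\end{theorem}

\begin{theorem}[P{\l}oski \cite{Plo}]\label{thm:plo}
Let $\hat y(z)$ be a formal solution of a system of analytic equations $f(z,y)=0$. There are convergent series $y(z,t)$, in $z$ and finitely many new variables $t$, and formal series $\hat t(z)$ with $\hat t(0)=0$, such that $f(z,y(z,t))=0$ and $\hat y(z)=y(z,\hat t(z))$.
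\end{theorem}

In this section $F_1,\ldots,F_q$ are independent elements of $\hO$ with $F(0)=0$, and $p=n-q$. Let $J\subset\CC[[z,z']]$ be the ideal generated by the $F_j(z)-F_j(z')$.

\begin{lemma}\label{lem:graph}
Let $\phi=(\phi_1,\phi_2):(T,0)\to(\CC^n\times\CC^n,0)$ be holomorphic, with $T$ reduced and irreducible. Assume that $F\circ\phi_1=F\circ\phi_2$, that $\phi_1$ has generic rank $n$, and that $\phi$ has generic rank at least $n+p$. Then this rank equals $n+p$, and the ideal $\hat P$ of Theorem~\ref{thm:gab} is a minimal prime of $J$, of dimension $n+p$, generated by convergent series.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:gab} applied to $\phi_1$, the prime ideal $\hat P\supset J$ contains no nonzero series in $z$ alone. In particular it does not contain the nonzero $q\times q$ minors of $DF(z)$. So the $q$ generators of $J$ are part of a regular system of parameters of the localization at $\hat P$. Hence $\dim\hat P\leqslant2n-q=n+p$, and in case of equality $\hat P$ is minimal over $J$. Theorem~\ref{thm:gab} gives equality and the remaining assertions.
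\end{proof}

\subsection*{\textit{First integrals}}
In the next theorem the vector fields need not commute.

\begin{theorem}\label{thm:fi}
Let $X_1,\ldots,X_p$ be independent germs of holomorphic vector fields with $q=n-p$ independent common first integrals $F_1,\ldots,F_q\in\hO$ vanishing at $0$. Assume that
\begin{enumerate}
\item[(a)] $F_1,\ldots,F_q$ is a regular sequence, or
\item[(b)] $q\leqslant2$.
\end{enumerate}
Then the $X_i$ have $q$ independent holomorphic common first integrals. In case {\rm(a)}, every formal first integral is approximated to any order by holomorphic ones.
\end{theorem}

In both cases we use the map
\begin{equation}\label{eq:flow}
\phi(z,s)=\bigl(z,\exp(s_1X_1)\circ\cdots\circ\exp(s_pX_p)(z)\bigr),
\end{equation}
which satisfies the hypotheses of Lemma~\ref{lem:graph}.

\begin{proof}[Proof in case {\rm(a)}]
Let $\hat P$ be the ideal attached to \eqref{eq:flow}, and let $P=\hat P\cap\CC\{z,z'\}$, which generates it. Choose linear coordinates $z=(x,y)\in\CC^p\times\CC^q$ such that the ideal $(F,x)$ has finite codimension. Then $\hat P+(z,x')$ has finite codimension too. So the domain $B=\CC\{z,z'\}/P$, of dimension $n+p$, is a finite extension of $\CC\{z,x'\}$. Let $d$ be its degree and $\mathrm{Tr}:B\to\CC\{z,x'\}$ its trace. For $g\in\cO$ put
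\[
\Pi g=\frac1d\,\mathrm{Tr}\bigl(g(z')\bigr)\Big|_{x'=0}\in\cO .
\]

Let $X_i$ act on the variable $z$. It annihilates the generators of $J$, so it preserves the minimal primes of $J$, and hence $P$. The induced derivation of $B$ preserves $\CC\{z,x'\}$, and therefore commutes with the trace. As it annihilates $g(z')$, the function $\Pi g$ is a first integral.

Being linear over $\CC\{z,x'\}$, the trace extends to the completions. Thus $\Pi$ extends to a map $\hO\to\hO$ which is continuous for the Krull topology. If $f$ is a formal first integral, then $f(z')-f(z)\in\hat P$, so that $\Pi f=f$. Hence the holomorphic first integrals $\Pi(j^kf)$ tend to $f$. For large $k$, the $\Pi(j^kF_j)$ are independent.
\end{proof}

\begin{proof}[Proof in case {\rm(b)}]
The case $q=1$ is covered by (a), so let $q=2$ and $p\geqslant1$. We construct a surface of leaves, and show that the leaves which accumulate at the origin form a contractible set in it.

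\smallskip\noindent{\it Step 1: an analytic relation.}
Call an irreducible germ $R\subset(\CC^n\times\CC^n,0)$ {\it admissible} if it has dimension $n+p$, both its projections have generic rank $n$, and $F(z)=F(z')$ on $R$. By Lemma~\ref{lem:graph} there are finitely many admissible germs. Let $\cR\subset U\times U$ be a representative of their union, where $U$ is a neighborhood of $0$ which we shrink when needed. Write $z\sim z'$ for $(z,z')\in\cR$. This relation is symmetric. It contains the image of \eqref{eq:flow}, and so it is reflexive. We claim that there is a set $\Sigma\subset U$ of measure zero such that
\begin{equation}\label{eq:trans}
z_1\sim z_2,\quad z_2\sim z_3,\quad z_2\notin\Sigma\quad\Longrightarrow\quad z_1\sim z_3 .
\end{equation}

Call a smooth point of $\cR$ {\it good} if both projections are submersions there. The other points lie in an analytic set of dimension less than $n+p$. So good points are dense in the fiber of $\cR$ over $z$ for almost every $z$. Let $T$ be an irreducible component of the germ $\{z_1\sim z_2\sim z_3\}$ at the origin. If $z_2$ has generic rank less than $n$ on $T$, we put its image in $\Sigma$. Otherwise, take a point of $T$ on no other component, such that good points are dense in the fiber over $z_2$. Moving $z_1$ and $z_3$ slightly in this fiber, we make $(z_1,z_2)$ and $(z_2,z_3)$ good. Near the resulting point, $z_1$ and $z_3$ are submersions on $T$, and $(z_1,z_3)$ has rank at least $n+p$. By Lemma~\ref{lem:graph}, the map $(z_1,z_3)$ sends $T$ into an admissible germ. This proves \eqref{eq:trans}.

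\smallskip\noindent{\it Step 2: the surface of leaves.}
Choose coordinates $z=(\xi,\zeta)\in\CC^{p+1}\times\CC$ with $F_1(0,\zeta)\neq0$. The map $(z,z')\mapsto(z,\xi')$ is then finite on $\cR$. Since $q=2$, its image is a hypersurface
\[
G(z,\xi')=\sum_\alpha G_\alpha(z)\,\xi'^{\alpha}=0 .
\]
Let $\pi:M\to U$ be the normalized blow-up of the ideal $\mathfrak a$ generated by the $G_\alpha$, and let $M_0=\pi^{-1}(0)$. Locally on $M$ we have $G(\pi m,\xi')=e(m)\tilde G(m,\xi')$, where $e$ generates $\mathfrak a\cO_M$ and none of the functions $\tilde G(m,\cdot)$ vanishes identically. Let $\cQ\subset M\times M$ be the strict transform of $\cR$. It has pure dimension $n+p$.

If $z\sim\tilde z$ and $z,\tilde z\notin\Sigma$, then by \eqref{eq:trans} the functions $G(z,\cdot)$ and $G(\tilde z,\cdot)$ have the same zero set in a fixed ball. Such pairs are dense in $\cR$. By Hurwitz's theorem, $\tilde G(m,\cdot)$ and $\tilde G(m',\cdot)$ have the same zero set in this ball for all $(m,m')\in\cQ$.

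Fix $m\in M_0$ and let $\cQ_m\subset M$ be the fiber of $\cQ$ over $m$. We claim that $\cQ_m\cap M_0$ is finite. Otherwise this projective variety contains an irreducible curve $\Gamma$. For $m'\in\Gamma$, the divisors of $\tilde G(m',\cdot)$ vary continuously and have the same support, so they are equal. The initial forms of the $\tilde G(m',\cdot)$ are then proportional. Hence some $G_\alpha$, viewed as a section of $\mathfrak a\cO_M$, has no zero on $\Gamma$. This is impossible, because $\mathfrak a\cO_M$ is ample on $M_0$.

It follows that $m'\mapsto\xi(\pi m')$ is a finite map on $\cQ_m$ near $M_0$. It takes its values in the hypersurface $\tilde G(m,\cdot)=0$ of $\CC^{p+1}$. So the fibers of $\cQ\to M$ have dimension $p$ at the points of $M_0\times M_0$, and then everywhere once $U$ is shrunk. As $M$ is normal, the projections $\cQ\to M$ are open.

The relation $\cQ$ is transitive. Indeed, let $(m_1,m_2)$ and $(m_2,m_3)$ belong to $\cQ$. By openness we may perturb the three points, keeping both pairs in $\cQ$, so that $\pi m_2\notin\Sigma$ and so that the divisor $\{e=0\}$ is nowhere dense in $\cQ_{m_2}$. We may then move $m_1$ and $m_3$ off this divisor. For the perturbed points \eqref{eq:trans} gives $(m_1,m_3)\in\cQ$, and we conclude because $\cQ$ is closed.

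By a theorem of B.~Kaup \cite{Kaup}, the quotient of a normal complex space by an open equivalence relation with closed analytic graph is a complex space. We obtain an open holomorphic map $\rho:M\to W=M/\cQ$ onto a surface, which is normal since $M$ is.

Choose resolutions $\tilde W\to W$ and $\tilde M\to M$ such that $\rho$ lifts to a holomorphic map $\tilde\rho:\tilde M\to\tilde W$, and such that the fiber $E$ of $\tilde\pi:\tilde M\to U$ over $0$ is a divisor with smooth components. The set $K=\tilde\rho(E)$ is compact, connected and analytic. If it is a curve, we arrange that its components are smooth.

\smallskip\noindent{\it Step 3: the formal first integrals descend.}
Let $f\in\CC[F_1,F_2]$ be nonzero, with $f(0)=0$. We claim that for each $w\in K$ there is a formal power series $g_w$ on $(\tilde W,w)$ such that
\begin{equation}\label{eq:desc}
f\circ\tilde\pi=g_w\circ\tilde\rho\quad\text{at every point of }E\cap\tilde\rho^{-1}(w).
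\end{equation}
The Taylor polynomials $f_k=j^kf$ satisfy $|f_k(z)-f_k(z')|=O\bigl((|z|+|z'|)^k\bigr)$ on $\cR$. Let $w_0$ be the image of $w$ in $W$. Take an irreducible germ of surface $S\subset M$, at a point of $M_0\cap\rho^{-1}(w_0)$, on which $\rho$ is finite. Let $g_k$ be the mean value of $f_k\circ\pi$ over the fibers of $S\to W$. It is holomorphic near $w_0$. By {\L}ojasiewicz's inequality, $|\pi(s)|=O(\mathrm{dist}(\rho(s),w_0)^\epsilon)$ on $S$ for some $\epsilon\in(0,1]$. Therefore
\[
g_{k+1}-g_k=O\bigl(\mathrm{dist}(\cdot,w_0)^{\epsilon k}\bigr),\qquad
g_k\circ\rho-f_k\circ\pi=O\bigl(\mathrm{dist}(\cdot,m)^{\epsilon k}\bigr)
\]
for every $m\in M_0\cap\rho^{-1}(w_0)$. Pull these estimates back to $\tilde W$ and $\tilde M$. They show that the Taylor series of the $g_k$ at $w$ converge in the Krull topology, and that the limit satisfies \eqref{eq:desc}.

In particular $\dim K\leqslant1$. Otherwise $\tilde\rho$ would have rank $2$ at some point of a component of $E$. As $f\circ\tilde\pi$ vanishes on $E$, this would give $g_w=0$ and $f=0$.

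\smallskip\noindent{\it Step 4: $K$ is contractible.}
Suppose that $K$ is a curve, with components $K_i$. For each $i$ choose a component $E_i$ of $E$ which is mapped onto $K_i$. For $f$ as above, $f\circ\tilde\pi$ has a well-defined order $a_i(f)\geqslant1$ along $E_i$ and a holomorphic leading coefficient there, namely those of $f_k\circ\tilde\pi$ for large $k$. By \eqref{eq:desc}, the order $v_i(f)$ of $g_w$ along $K_i$ equals $a_i(f)$ divided by the multiplicity of $E_i$ in $\tilde\rho^*K_i$. It is thus positive and independent of $w\in K_i$.

Put $Z(f)=\sum v_i(f)K_i$, and let $h_w$ be a local equation of $Z(f)$ at $w$. Then $g_w/h_w$ is a formal power series. Its pull-back to $E_i$ is the quotient of the leading coefficients of $f\circ\tilde\pi$ and $h_w\circ\tilde\rho$, so it converges. These pull-backs define a nonzero holomorphic section $\sigma_i(f)$ of $\tilde\rho^*\cO(-Z(f))$ on $E_i$. Passing to the Stein factorization of $E_i\to K_i$, we see that
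\[
Z(f)\cdot K_i\leqslant0,
\]
and that in case of equality this bundle has a one-dimensional space of sections.

We show that one of these inequalities is strict for some $f$. Suppose not. By Zariski's lemma the kernel of the intersection matrix $(K_i\cdot K_j)$ is then a line, which contains all the $Z(f)$. So $a_1(f)=a_1(f')$ implies $Z(f)=Z(f')$, hence $\sigma_1(f')=c\,\sigma_1(f)$ for some constant $c$, and $a_1(f'-cf)>a_1(f)$. We now argue as in Ziglin's lemma \cite{Zig}. For independent $f,g\in\CC[F_1,F_2]$ vanishing at $0$, put
\[
\nu(f,g)=\mathrm{ord}_{E_1}\tilde\pi^*(df\wedge dg)-a_1(f)-a_1(g).
\]
This is an integer not less than $-2$. Let $a=a_1(f)$ and $b=a_1(g)$, and choose $c$ such that $g'=g^a-cf^b$ has $a_1(g')>ab$. Since $df\wedge dg'=ag^{a-1}df\wedge dg$, we have $\nu(f,g')<\nu(f,g)$. Starting from $(F_1,F_2)$ we obtain an infinite descent, which is absurd.

By Zariski's lemma again, the intersection matrix is negative definite. Grauert's criterion \cite{Gra} says that $K$ can then be contracted to a point of a normal surface. So there are two independent holomorphic functions on a neighborhood of $K$. This is also true if $K$ is a point. Their pull-backs to $\tilde M$ are holomorphic near $E$ and descend to independent germs on $(\CC^n,0)$. These germs are first integrals, because $\cR$ contains the image of \eqref{eq:flow}.
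\end{proof}

\begin{corollary}
Suppose that the first integrals $F_j$ of an integrable family are formal power series satisfying {\rm(a)} or {\rm(b)}. Then they can be replaced by holomorphic ones.
\end{corollary}

\begin{proof}
Clear the denominators of the $X_i$ and apply Theorem~\ref{thm:fi}. The fields $Y_i$ of Theorem~\ref{thm:main} are combinations of the $X_l$, so they annihilate the $q$ first integrals obtained. The $R_i$ generate a finite group of symmetries. Each of these first integrals is therefore a root of a monic polynomial whose coefficients are first integrals invariant under the family. Among all these coefficients, $q$ are independent.
\end{proof}

\subsection*{\textit{Conjugacies}}
Let $(X,F)$ be a holomorphic integrable system with $F(0)=0$. A point is {\it regular} if neither $X_1\wedge\cdots\wedge X_p$ nor $dF_1\wedge\cdots\wedge dF_q$ vanishes there. For $c=(c_1,\ldots,c_p)\in\CC[[u_1,\ldots,u_q]]^p$ with $c(0)=0$, put
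\[
T_c=\exp\Bigl(\sum_ic_i(F)X_i\Bigr).
\]
This is a symmetry which commutes with all symmetries, and $T_{c+c'}=T_c\circ T_{c'}$.

\begin{theorem}\label{thm:conj}
Let $(X,F)$ and $(X',F')$ be holomorphic integrable systems of type $(p,q)$, and assume that regular points are dense in $F^{-1}(0)$. Let $\hat\Psi$ be a formal diffeomorphism with $\hat\Psi^*X_i'=X_i$ and $F'\circ\hat\Psi=F$. Then there are series $c$, of arbitrarily high order, such that $\Psi=\hat\Psi\circ T_c$ converges.

The germ $\Psi$ conjugates the two systems, and $\Psi\circ\Phi\circ\Psi^{-1}=\hat\Psi\circ\Phi\circ\hat\Psi^{-1}$ for every symmetry $\Phi$ of $(X,F)$. If $X_i$ and $X_i'$ are the Hamiltonian vector fields of $F_i$ and $F_i'$, and $\hat\Psi$ is symplectic, then $\Psi$ can be chosen symplectic.
\end{theorem}

Fix a $p\times p$ minor $\Delta$ of the matrix $(X_iz_j)$ which does not vanish identically on $F^{-1}(0)$. We first solve the linear problem.

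\begin{lemma}\label{lem:linear}
Let $g\in\Delta^{-1}\hO$ be such that all the $X_jg$ are convergent meromorphic functions. Then $g+c(F)\in\Delta^{-1}\cO$ for some $c\in\CC[[u_1,\ldots,u_q]]$, which can be chosen of arbitrarily high order.
\end{lemma}

\begin{proof}
The fibers of $F$ have dimension $p$ and meet the critical set of $F$ in dimension less than $p$. So the space $\{F(z)=F(z')\}$ is a complete intersection of dimension $q+2p$. It is smooth unless both $z$ and $z'$ are critical, that is, outside a set of dimension at most $q+2p-2$. Hence it is normal, and $J$ is prime.

Put $a=\Delta g$ and $b(z,z')=a(z)\Delta(z')-\Delta(z)a(z')$. Let $\phi=(z,\phi_2)$ be the map \eqref{eq:flow} with each $s_i$ replaced by $\Delta(z)s_i$. Then $\Delta\circ\phi_2$ is $\Delta(z)$ times a unit. The difference $g\circ\phi_2-g(z)$ vanishes at $s=0$. Its derivatives $\Delta(z)\,(X_jg)\circ\phi_2$ with respect to the $s_j$ converge, and have powers of $\Delta(z)$ as denominators. So $b\circ\phi$ converges. By Lemma~\ref{lem:graph} and Theorem~\ref{thm:gab}, $b$ is congruent modulo $J$ to a convergent series.

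Choose $p$ linear forms $x$ such that $(F,x)$ is a finite map, and a basis $(e_\beta)$ of the free $\CC\{F,x\}$-module $\cO$. Every $h\in\hO$ has a unique expansion $\sum h_{\alpha\beta}(F)x^\alpha e_\beta$. Likewise, modulo $J$, the formal (resp.\ convergent) series in $(z,z')$ form a free module with basis $e_\beta(z')$ over $\CC[[z,x']]$ (resp.\ $\CC\{z,x'\}$). Thus the coefficient of $x'^\alpha e_\beta(z')$ in $b$, which is
\[
a\,\Delta_{\alpha\beta}(F)-\Delta\,a_{\alpha\beta}(F),
\]
converges. Since $\Delta$ is not in the ideal $(F)$, some $\Delta_{\alpha\beta}$ is a unit. We take $c=-a_{\alpha\beta}/\Delta_{\alpha\beta}$, and we may subtract from it any of its Taylor polynomials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Let $\Delta'_\alpha$ be the $p\times p$ minors of $(X_i'z_j)$. Together with suitable formal series $h_\alpha$, the map $\hat\Psi$ solves the analytic equations
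\[
F'(\psi)=F(z),\qquad\sum_\alpha h_\alpha\Delta'_\alpha(\psi)=\Delta(z).
\]
By Theorem~\ref{thm:plo} there is a convergent family of solutions $\psi(z,t)$, $h_\alpha(z,t)$ with $\hat\Psi=\psi(z,\hat t(z))$. Translating $t$ by a linear function of $z$, we may assume that $\psi(\cdot,0)$ is a diffeomorphism.

Let $\delta$ be one of the commuting derivations $\partial_{t_l}$ and $X_j$, the latter acting on $z$. Since $\delta(F'\circ\psi)=0$, we have
\[
\delta\psi=\sum_i\tau_i(\delta)\,X_i'(\psi)
\]
with meromorphic $\tau_i(\delta)$. By Cramer's rule each $\Delta'_\alpha(\psi)\tau_i(\delta)$ is holomorphic, and hence so is $\Delta(z)\tau_i(\delta)$. As the $X_i'$ commute, $\delta\tau_i(\delta')=\delta'\tau_i(\delta)$. So there are functions $g_i\in\Delta^{-1}\CC\{z,t\}$, vanishing at $t=0$, such that
\[
\tau_i(\partial_{t_l})=\partial_{t_l}g_i,\qquad\tau_i(X_j)=\tau_i(X_j)|_{t=0}+X_jg_i .
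\]
Put $\hat g_i=g_i(z,\hat t(z))$. By the chain rule, the identity $X_j\hat\Psi=X_j'(\hat\Psi)$ reads
\[
X_j\hat g_i=\delta_{ij}-\tau_i(X_j)|_{t=0}.
\]
Lemma~\ref{lem:linear} provides series $c_i$ of high order such that $g_i^0=\hat g_i+c_i(F)$ converges.

For $v\in\CC^p$ put $\Xi(z,t,v)=\exp(\sum v_iX_i')(\psi(z,t))$. Then $\hat\Psi\circ T_c=\Xi(z,\hat t,c(F))$. The pair $(\hat t,c(F))$ is a formal solution of the analytic equations
\[
\Delta(z)\bigl(g_i(z,t)+v_i-g_i^0(z)\bigr)=0,\qquad i=1,\ldots,p.
\]
By Theorem~\ref{thm:plo}, it is obtained from a convergent family of solutions $t(z,\sigma)$, $v(z,\sigma)$ by substituting formal series for $\sigma$. Along this family,
\[
\partial_{\sigma_l}\Xi=\sum_i\partial_{\sigma_l}(g_i+v_i)\,X_i'(\Xi)=0 .
\]
Hence $\hat\Psi\circ T_c=\Xi(z,t(z,0),v(z,0))$ converges. The conjugation properties follow from those of $T_c$.

In the Hamiltonian case, say $\iota_{X_i}\omega=dF_i$, put $\gamma_c=\sum c_i\,du_i$. Cartan's formula gives $T_c^*\omega=\omega+F^*d\gamma_c$. So $F^*d\gamma_c=\Psi^*\omega-\omega$ converges. By Cramer's rule the coefficients of $d\gamma_c$ converge after composition with $F$, and then they converge by Theorem~\ref{thm:gab}. Let $\gamma_{c'}$ be the radial primitive of $d\gamma_c$. It is convergent and of high order. The germ $\Psi\circ T_{-c'}=\hat\Psi\circ T_{c-c'}$ is convergent and symplectic.
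\end{proof}

The hypotheses of Theorems~\ref{thm:fi} and \ref{thm:conj} cannot simply be dropped.

\begin{example}\label{ex:counter}
Let $O(x,y)=(x,xy,xye^y)$. Osgood \cite{Osg} showed that $h\circ O\neq0$ for every nonzero formal series $h$. Gabrielov \cite{Gab71} found a divergent series $\hat h$, with $\hat h(0)=0$, such that $H=\hat h\circ O$ converges. On $\CC^6$, with coordinates $u,x,y$ and $v\in\CC^3$, the vector fields
\[
X=u\partial_x-\sum_l(\partial_xO_l)\partial_{v_l},\qquad Y=u\partial_y-\sum_l(\partial_yO_l)\partial_{v_l}
\]
commute and have the four first integrals $u$ and $w=O(x,y)+uv$.

Every formal first integral $I$ of $X$ and $Y$ is a power series in $(u,w)$. Indeed, give $u$ weight $1$ and $v$ weight $-1$. The component $I_j$ of weight $j$ is a first integral, and its restriction to $x=y=0$ has the form $u^jh_j(uv)$. A first integral is determined by this restriction, as one sees from its terms of lowest degree in $(x,y)$. So $I_j=u^jh_j(w)$. For $j<0$ this forces $h_j\circ O=0$, that is, $h_j=0$.

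The formal power series $\hat g=(H-\hat h(w))/u$ satisfies $X\hat g=\partial_xH$ and $Y\hat g=\partial_yH$. So the commuting holomorphic vector fields
\[
\tilde X=X+(\partial_xH)\,t\partial_t,\qquad\tilde Y=Y+(\partial_yH)\,t\partial_t
\]
on $\CC^7$ have the five independent formal first integrals $u$, $w$ and $te^{-\hat g}$. We claim that their holomorphic first integrals do not depend on $t$, so that at most four of them are independent.

Let $\sum s_mt^m$ be a holomorphic first integral and let $m\geqslant1$. Then $s_me^{m\hat g}$ is a formal first integral of $X$ and $Y$, say $\sum_ia_i(w)u^i$. Restricting to $x=y=0$ gives $s_m(u,0,0,w/u)=e^{m\hat h(w)/u}\sum_ia_i(w)u^i$. Multiply by $e^{\zeta/u}$ and take the coefficient of $u^{-1}$. For small $r$ we find
\[
\sum_{i\geqslant0}a_i(w)\frac{(\zeta+m\hat h(w))^{i+1}}{(i+1)!}
=\frac1{2\pi\sqrt{-1}}\oint_{|u|=r}s_m(u,0,0,w/u)\,e^{\zeta/u}\,du .
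\]
This is a convergent series in $(w,\zeta)$ with the divergent root $\zeta=-m\hat h(w)$, so it is zero. Thus all the $a_i$ vanish, and $s_m=0$.

It follows that Theorem~\ref{thm:fi} fails in general for $q=5$. We do not know whether it holds without (a) for $q=3$ or $4$. Moreover, the holomorphic integrable systems $(\tilde X,\tilde Y,t\partial_t,u,w)$ and $(X,Y,t\partial_t,u,w)$ of type $(3,4)$ are formally conjugate by $t\mapsto te^{-\hat g}$. They are not analytically conjugate, since $X$ and $Y$ have five independent holomorphic first integrals on $\CC^7$.
\end{example}

\section{Real case}

We now consider real analytic germs on $(\RR^n,0)$. They are regarded as holomorphic germs which commute with complex conjugation, and all hypotheses refer to the complexified objects. The linear parts need not be diagonalizable over $\RR$ or over $\CC$.

\begin{theorem}
If the data of Theorem~\ref{thm:main}, \ref{thm:fi} or \ref{thm:conj} are real, then the diffeomorphisms, vector fields and first integrals in the conclusion can be chosen real.
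\end{theorem}

\begin{proof}
In Theorem~\ref{thm:main}, the $S_i$ and $N_i$ are real by the uniqueness in Lemma~\ref{lem:jordan}. So conjugation preserves $A$, its unique maximal compact subgroup $A_c$, and the Haar measure of $A_c$. The average \eqref{eq:bochner} is therefore real, and so is the correction given by Moser's method. The real points of $A$ form an abelian Lie group with finitely many components. Hence $S_i^e=\exp(eY_i')$ for some $e\geqslant1$ and some real $Y_i'$ in its Lie algebra. With this choice $R_i$ and $Y_i$ are real.

In Theorem~\ref{thm:fi}, take the real and imaginary parts of the coefficients of $q$ independent holomorphic first integrals. This gives $2q$ real first integrals, of which $q$ are independent. The real part of an approximation of a real formal first integral is again an approximation of it.

In Theorem~\ref{thm:conj}, if $\hat\Psi\circ T_c$ converges, so does its conjugate $\hat\Psi\circ T_{\bar c}$. Then $T_{\bar c-c}$ converges, and so does $T_{(\bar c-c)/2}$ by Proposition~\ref{prop:key}. Hence $\hat\Psi\circ T_{(c+\bar c)/2}$ is real and convergent. In the symplectic case $\gamma_c$ is closed, hence so is its real part, and this germ is symplectic.
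\end{proof}

\end{document}
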